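\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem{problem}[lemma]{Problem}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sys}{sys}

\title{\bfseries Sturmian sequences, continued fractions, and recurrent non-dense orbits of diagonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

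\begin{document}
\maketitle

\begin{abstract}
A closed set that is invariant under one arithmetic map is expected to spread out densely under a second, independent one. We show that sets built from Sturmian sequences are exceptions to this principle. Our results include:
\begin{itemize}
\item in every base $b$, an infinite minimal $\times b$-invariant set none of whose points has a dense orbit under the Gauss map, which answers a problem of Hochman in the negative;
\item an explicit orbit closure for the full diagonal group on $\SL_3(\R)/\SL_3(\Z)$ that consists of the orbit of $\Z^3$ and a continuum of recurrent orbits, each of them dense in it; and
\item recurrent orbits that are neither dense nor locally closed on a Hilbert modular space.
\end{itemize}
The last two results disprove the corrected form of Margulis' orbit closure conjecture, according to which the boundary of a non-dense orbit lies in finitely many closed orbits of proper subgroups.
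\end{abstract}

\tableofcontents

\section{Introduction}

The map $T_b\colon x\mapsto bx \bmod 1$ has as many closed invariant sets as there are subshifts on $b$ symbols. Furstenberg \cite{Fur} discovered that almost none of them survives a second map: an infinite closed subset of the circle that is invariant under $T_2$ and $T_3$ is the whole circle. Similar rigidity is expected when the second map is the Gauss map $x\mapsto 1/x\bmod 1$, and when the two maps are independent diagonal matrices acting on a space of lattices.

In this paper we show that the simplest aperiodic subshifts, the Sturmian shifts, give exceptions in both settings. A Sturmian sequence contains long periodic stretches and long palindromes. Each of these produces a good rational approximation, and the approximations account for every scale, with only bounded gaps in between.

\subsection{Preview of the main results}

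Let $\theta=(\sqrt5-1)/2$, and let $s_n=\lfloor n\theta\rfloor-\lfloor (n-1)\theta\rfloor$, $n\in\Z$, be the Fibonacci sequence of zeros and ones. The $T_2$-orbit closure of $\sum_{n\ge1}s_n2^{-n}$ is a Cantor set. By Theorem~\ref{thm:A}, there is an interval that the Gauss orbit of no point of this set ever enters.

Now put $\tau=(3+\sqrt5)/2$, and let $\Lambda$ be the unimodular lattice spanned by the columns of
\[
\begin{pmatrix}
1/\sqrt5 & \tau/\sqrt5 & \sum_{n\ge1}s_n\tau^{1-2n}\\[2pt]
1/\sqrt5 & \tau^{-1}/\sqrt5 & \sum_{n\le0}s_n\tau^{2n-1}\\[2pt]
0&0&\sqrt5
\end{pmatrix}.
\]
By Theorem~\ref{thm:B}, the orbit of $\Lambda$ under the group of positive diagonal matrices is recurrent. Its closure contains uncountably many orbits, yet has the same Hausdorff dimension as a single orbit.

\subsection{History and context}

Hochman \cite{Hoc} recently proved that if $a$ and $b$ are multiplicatively independent, then almost every point of a non-atomic ergodic $T_b$-invariant measure has a dense $T_a$-orbit, even when the entropy is zero. For measures of positive entropy, the analogous statement with the Gauss map in place of $T_a$ is due to Einsiedler, Fishman and Shapira \cite{EFS}. Hochman asked what happens in general, and singled out sets of dimension zero.

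\begin{problem}[{\cite[Section 1.3]{Hoc}}]\label{prob}
Does a closed $T_b$-invariant set contain points with a dense orbit under the Gauss map?
\end{problem}

Finite sets must of course be excluded. The case that corresponds to Hochman's theorem is that of a set carrying a non-atomic invariant measure.

The Gauss map codes the geodesic flow on the modular surface, and Problem~\ref{prob} is closely related to the study of higher rank diagonal actions. Let $G$ be a semisimple Lie group of real rank at least two without compact factors, $\Gamma$ an irreducible lattice, and $A$ the identity component of a maximal split torus. Margulis \cite{Mar} conjectured that $A$-orbit closures in $G/\Gamma$ are homogeneous, unless the orbit lies in a closed orbit of a subgroup on which the action has a factor of rank one. For $\SL_n(\R)/\SL_n(\Z)$, Lindenstrauss and Weiss \cite{LW} proved homogeneity when the closure contains a compact orbit. Einsiedler, Katok and Lindenstrauss \cite{EKL} classified the ergodic measures of positive entropy.

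The conjecture as first stated is false. Maucourant \cite{Mau} gave counterexamples for certain subgroups of $A$. For $A$ itself, counterexamples were given on $\SL_3(\R)/\SL_3(\Z)$ by Shapira \cite{Sha} and Lindenstrauss and Shapira \cite{LS}, and on Hilbert modular spaces by Tomanov \cite{Tom}. The irregular $A$-orbits in these works are transient: they spiral towards finitely many closed orbits of smaller groups. This led to the following corrected conjecture, proposed in \cite{Tom} (compare also \cite{LS}). We state it in our own words, for the two spaces that concern us.

\begin{conjecture}\label{conj}
Let $G/\Gamma$ be $\SL_3(\R)/\SL_3(\Z)$ or the Hilbert modular space of a real quadratic field. For every $p\in G/\Gamma$, either $Ap$ is dense, or $\overline{Ap}\setminus Ap$ is contained in a finite union of closed orbits of proper reductive subgroups of $G$.
\end{conjecture}

Our counterexamples do not depend on the details of this formulation. They remain counterexamples if one allows countably many closed orbits of arbitrary proper closed subgroups.

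Several of our ingredients are classical. The continued fractions of numbers with Sturmian digits were computed by B\"ohmer \cite{Boh} and Adams and Davison \cite{AD} for characteristic sequences, and by Bugeaud and Laurent \cite{BL} in general. A negative answer to Problem~\ref{prob} can also be extracted from the expansions in \cite{BL}. We give a short direct proof, whose two-parameter form yields Theorem~\ref{thm:C}. Squares and palindromes in Sturmian words have been used to produce rational approximations in, for instance, \cite{ADQZ} and \cite{Roy}. Our map from sequences to the torus is an arithmetic coding in the sense of Vershik \cite{Ver}. The main new contribution is the construction of the orbits in Theorems~\ref{thm:B} and~\ref{thm:C}, and the computation of the closure in Theorem~\ref{thm:B}.

\subsection{Main results}

Fix an irrational $\theta\in(0,1)$. For $\rho\notin\Q+\Q\theta$, put
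\begin{equation}\label{eq:generic}
c_n=\lfloor n\theta+\rho\rfloor,\qquad s_n=c_n-c_{n-1}\qquad(n\in\Z).
\end{equation}
We call such a sequence $s\in\{0,1\}^\Z$ \emph{generic}. The \emph{Sturmian shift} $\Sigma=\Sigma_\theta$ is the closure of the set of generic sequences. We write $a_r(x)$ for the $r$-th partial quotient of an irrational number $x$.

\begin{maintheorem}\label{thm:A}
Let $b\ge2$ be an integer and let $X=\{(b-1)\sum_{n\ge1}s_nb^{-n} : s\in\Sigma\}$. Then $X$ is an infinite, closed, minimal $T_b$-invariant set of irrational numbers, and
\[
\lim_{r\to\infty}\ \min_{x\in X}\ \max\{a_{r+1}(x),\dots,a_{r+12b}(x)\}=\infty .
\]
In particular, some open subinterval of $(0,1)$ is avoided by the Gauss orbit of every point of $X$.
\end{maintheorem}

Every invariant measure on an infinite minimal set is non-atomic, so the analogue of Hochman's theorem for the Gauss map fails as well.

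Let $\tau=(3+\sqrt5)/2$ and $\OO=\Z[\tau]$, the ring of integers of $\Q(\sqrt5)$. We denote Galois conjugation by $\xi\mapsto\xi'$. Thus $\tau'=\tau^{-1}$ and $\tau-\tau^{-1}=\sqrt5$. The lattice
\[
L=\{(\xi,\xi')/\sqrt5 : \xi\in\OO\}\subseteq\R^2
\]
has covolume $1/\sqrt5$. For a bounded sequence $w\in\Z^\Z$ and $m\in\Z$, put
\[
\pi_m(w)=\Big(\sum_{n>m}w_n\tau^{1-2n},\ \sum_{n\le m}w_n\tau^{2n-1}\Big).
\]
To each $s\in\{0,1\}^\Z$ we attach the unimodular lattice
\[
\Lambda_s=(L\times\{0\})+\Z\,(\pi_0(s),\sqrt5)\subseteq\R^3 .
\]
We identify $\SL_3(\R)/\SL_3(\Z)$ with the space of unimodular lattices in $\R^3$. An orbit $Ap$ is \emph{recurrent} if $g_ip\to p$ for some sequence $g_i\to\infty$ in $A$.

\begin{maintheorem}\label{thm:B}
Let $A$ be the group of positive diagonal matrices in $\SL_3(\R)$, let $\Omega=\bigcup_{s\in\Sigma}A\Lambda_s$, and let $F=\Omega\cup A\Z^3$. For every $\Lambda\in\Omega$,
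\[
\overline{A\Lambda}=F .
\]
The set $F$ has Hausdorff dimension $2$, and $\Omega$ consists of a continuum of orbits, all of them recurrent. For $\Lambda\in\Omega$, the set $F\setminus A\Lambda$ is not contained in a countable union of closed orbits of proper closed subgroups of $\SL_3(\R)$. As $\theta$ varies, one obtains a continuum of distinct sets $F$.
\end{maintheorem}

For our last result, embed $\SL_2(\OO)$ in $\SL_2(\R)^2$ by $\gamma\mapsto(\gamma,\gamma')$.

\begin{maintheorem}\label{thm:C}
Let $A$ be the group of pairs of positive diagonal matrices in $\SL_2(\R)^2$. There is a point $p\in\SL_2(\R)^2/\SL_2(\OO)$ whose $A$-orbit is recurrent and not dense. Its closure contains a continuum of orbits that are dense in it. The set $\overline{Ap}\setminus Ap$ is not contained in a countable union of closed orbits of proper closed subgroups.
\end{maintheorem}

Each of Theorems~\ref{thm:B} and~\ref{thm:C} disproves Conjecture~\ref{conj}. Our orbits are unbounded, so they say nothing about Margulis' conjecture on bounded orbits or about Littlewood's conjecture.

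\subsection{Overview of the paper}

Section~\ref{sec:words} locates the periodic stretches and the palindromes of a Sturmian sequence. Section~\ref{sec:lattices} turns the former into vectors of $\Lambda_s$ and the latter into vectors of the dual lattice. It also proves the assertions about recurrence and about subgroups. The three theorems are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:open} lists some questions.

\section{Periods and palindromes in Sturmian sequences}\label{sec:words}

We write $\|x\|$ for the distance from $x$ to $\Z$, and $(\sigma w)_n=w_{n+1}$ for the shift. We use the following standard facts \cite[Chapter 2]{Lot}. The system $(\Sigma,\sigma)$ is minimal, has the cardinality of the continuum, and has $N+1$ words of length $N$. In each tail of each $s\in\Sigma$ the digit $1$ has frequency $\theta$, so no tail is periodic.

We also use repeatedly that, since $\theta$ is irrational,
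\begin{equation}\label{eq:null}
\text{if $k_i$ are non-zero integers and $\|k_i\theta\|\to0$, then $|k_i|\to\infty$.}
\end{equation}

Throughout this section, $s$ is generic, $c_n$ and $\rho$ are as in \eqref{eq:generic}, and $\varphi(j)=j\theta+\rho-c_j\in(0,1)$.

\subsection{Periods, centres and their classes}

\begin{definition}\leavevmode
\begin{itemize}
\item A \emph{period} is a pair $(\ell,p)\in\Z^2$ with $\ell\ge1$ whose \emph{error} $\delta=\ell\theta-p$ satisfies $|\delta|<1$. Its \emph{length} is $\ell$.
\item An integer $j$ is a \emph{break} of this period if $\varphi(j)+\delta\notin(0,1)$. In that case $2j+\ell$ is a \emph{mark} of the period.
\item A \emph{centre} is a pair $(\mu,k)\in\Z^2$ whose \emph{error} $y=\mu\theta+2\rho-k$ satisfies $|y|<1$.
\item The \emph{class} of a period or a centre is its residue in $(\Z/2\Z)^2$.
\item The \emph{radius} of a centre with error $y$ is the least length of a period of the same class whose error satisfies $|\delta|<|y|$.
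\end{itemize}
\end{definition}

Errors are never zero. Within each class, the errors of the periods are dense in $(-1,1)$, and so are those of the centres. In particular, the radius is finite.

The breaks of a period are the times at which the rotation by $\theta$ visits an arc of length $|\delta|$. They are therefore unbounded in both directions. Let $\varepsilon(h)$ be the length of the longest arc left free by $\theta,2\theta,\dots,h\theta$ in $\R/\Z$. The function $\varepsilon$ is non-increasing and tends to $0$, and
\begin{equation}\label{eq:gap}
\text{if two consecutive breaks differ by more than $h$, then $|\delta|\le\varepsilon(h)$.}
\end{equation}

\begin{lemma}\label{lem:marks}
Let $(\ell,p)$ be a period with error $\delta$.
\begin{enumerate}
\item[(i)] The difference $c_{j+\ell}-c_j$ equals $p+\sgn\delta$ if $j$ is a break, and equals $p$ otherwise.
\item[(ii)] An integer $\mu$ is a mark if and only if there is a centre $(\mu,k)$ of the same class as $(\ell,p)$ with error $|y|<|\delta|$.
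\end{enumerate}
\end{lemma}

\begin{proof}
Put $t=j\theta+\rho$. Then $c_{j+\ell}-c_j=p+\lfloor t+\delta\rfloor-\lfloor t\rfloor$, which gives (i). The integer $j$ is a break exactly when some integer $r$ lies strictly between $t$ and $t+\delta$, that is, when $|2(t-r)+\delta|<|\delta|$. Now $2(t-r)+\delta=(2j+\ell)\theta+2\rho-(2r+p)$, and the pairs $(2j+\ell,2r+p)$ run through the class of $(\ell,p)$. This gives (ii).
\end{proof}

\begin{lemma}\label{lem:pal}
Let $(\mu,k)$ be a centre of non-zero class and radius $R$. Then $s_n=s_{\mu+1-n}$ whenever $|2n-1-\mu|<R-1$.
\end{lemma}

\begin{proof}
Let $y$ be the error of the centre, and put $t=j\theta+\rho$. Since $(\mu-j)\theta+\rho=k+y-t$ is not an integer,
\[
c_j+c_{\mu-j}=k-1+\lfloor t\rfloor-\lfloor t-y\rfloor .
\]
Suppose that this differs from $k-1$. Then some integer $r$ lies strictly between $t-y$ and $t$, so
\[
|(2j-\mu)\theta-(2r-k)|=|2(t-r)-y|<|y|<1 .
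\]
The pair $(2j-\mu,2r-k)$ has the same class as $(\mu,k)$. Its first entry is not zero, for otherwise the inequality would force the second entry, and hence the class, to be zero. So this pair or its negative is a period, and $|2j-\mu|\ge R$ by the definition of the radius.

Thus $c_j+c_{\mu-j}=k-1$ whenever $|2j-\mu|<R$. The lemma follows on subtracting the cases $j=n$ and $j=n-1$.
\end{proof}

\subsection{A periodic stretch at every position and scale}

The next lemma is used for Theorems~\ref{thm:A} and~\ref{thm:C}. It says that the squares $[\ell,n'-n)\times[n+\ell,n')$, where $n<n'$ are consecutive breaks of a period of length $\ell$, cover a half-plane.

\begin{lemma}\label{lem:cover}
For all integers $h\ge1$ and $m$, there is a period $(\ell,p)$ with consecutive breaks $n<n'$ such that
\[
\ell\le h<n'-n\qquad\text{and}\qquad n+\ell\le m<n' .
\]
Moreover, $\|\ell\theta\|$, $\|(n'-n)\theta\|$, $\|(n+\ell)\theta+\rho\|$ and $\|n'\theta+\rho\|$ are all at most $\varepsilon(h)$.
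\end{lemma}

\begin{proof}
Call a period $(\ell,p)$ with error $\delta$ \emph{admissible} if
\begin{enumerate}
\item[(a)] no number $i\theta-r$ with $0<i\le\ell$ and $r\in\Z$ lies strictly between $0$ and $\delta$, and
\item[(b)] it has no break in $(m-\ell,m]$.
\end{enumerate}
The period $(1,s_{m+1})$ is admissible. Let $(\ell,p)$ be a longest admissible period with $\ell\le h$, and let $n\le m<n'$ be consecutive breaks. By (b), $n+\ell\le m$, so $g=n'-n$ exceeds $\ell$. We show that $(g,c_{n'}-c_n)$ is an admissible period. This implies $g>h$. The last assertion then follows from \eqref{eq:gap}, because each of the four quantities is at most $|\delta|$.

Replacing $(\theta,\rho)$ by $(-\theta,-\rho)$ replaces $\varphi$ by $1-\varphi$ and $\delta$ by $-\delta$, so we may assume $\delta>0$. In the rest of the proof, ``break'' refers to $(\ell,p)$. The breaks are the $j$ with $\varphi(j)\in J=(1-\delta,1)$. The new period has error $\delta'=\varphi(n')-\varphi(n)$, and $|\delta'|<\delta$.

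If $\gamma=i\theta-r$ with $0<i\le g$ lay strictly between $0$ and $\delta'$, then $i<g$ and $\varphi(n+i)=\varphi(n)+\gamma\in J$. This is impossible, so the new period satisfies (a). To verify (b), suppose that $m-g<j\le m$ and $\varphi(j)+\delta'\notin(0,1)$. Note that $j\ne n$.

Suppose first that $\delta'>0$. Then $\varphi(j)\in J$, so $j$ is a break, and hence $j<n$. Also $\varphi(j)+\delta'-\delta\in J$, so $j+g-\ell$ is a break. But $n\le m-\ell<j+g-\ell<n'$, a contradiction.

Suppose next that $\delta'<0$, so that $\varphi(j)<-\delta'<\delta$. Then $\varphi(j-\ell)=\varphi(j)+1-\delta$ and $\varphi(j+g)=\varphi(j)+1+\delta'$ lie in $J$. The break $j-\ell$ is less than $n'$, so $j\le n+\ell$. The break $j+g$ exceeds $n$, so $j\ge n$. Thus $0<j-n\le\ell$. The number $\gamma=\varphi(j)+1-\varphi(n)$ is congruent to $(j-n)\theta$ modulo $1$, and
\[
0<\gamma<-\delta'+1-\varphi(n)=1-\varphi(n')<\delta .
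\]
This contradicts (a) for $(\ell,p)$.
\end{proof}

\section{From sequences to lattices}\label{sec:lattices}

The matrix $D=\diag(\tau,\tau^{-1})$ preserves $L$, so it acts on the torus $\R^2/L$.

\subsection{The coding}

\begin{lemma}\label{lem:coding}
The class $\pi(w)$ of $\pi_m(w)$ in $\R^2/L$ does not depend on $m$. The map $\pi$ is additive, vanishes on constant sequences, and satisfies $\pi(\sigma w)=D^2\pi(w)$. The map $\pi_0$ is continuous on $\{0,1\}^\Z$. On this set, its first coordinate determines $(w_n)_{n>0}$ and its second coordinate determines $(w_n)_{n\le0}$.
\end{lemma}

\begin{proof}
We have $\pi_{m-1}(w)-\pi_m(w)=(\xi,\xi')/\sqrt5$ with $\xi=w_m\sqrt5\,\tau^{1-2m}\in\OO$. The constant sequence $1$ has $\pi_0(1)=(1,1)/\sqrt5\in L$. Also $\pi_m(\sigma w)=D^2\pi_{m+1}(w)$. Continuity is clear, and the last assertion holds because $\tau^2>2$.
\end{proof}

\subsection{Vectors from periods and dual vectors from palindromes}

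The number
\[
U_\ell=\frac{\tau^\ell-\tau^{-\ell}}{\sqrt5}=\sum_{i=0}^{\ell-1}\tau^{2i+1-\ell}
\]
lies in $\OO$ and is fixed by conjugation, so it is a rational integer.

\begin{lemma}\label{lem:vector}
Let $(\ell,p)$ be a period with error $\delta$ and set of marks $M$. Let $\mu^-<\mu^+$ be consecutive marks, and put
\[
e=\Big(\sum_{\mu\in M,\ \mu\ge\mu^+}\tau^{-\mu},\ \sum_{\mu\in M,\ \mu\le\mu^-}\tau^{\mu}\Big).
\]
Then $U_\ell\,\pi_0(s)\equiv(\sgn\delta)\,e \pmod L$. Consequently, $\Lambda_s$ contains the vector
\[
v=\big(e,\ (\sgn\delta)(\tau^\ell-\tau^{-\ell})\big).
\]
\end{lemma}

\begin{proof}
The matrix $\sum_{i=0}^{\ell-1}D^{2i+1-\ell}$ is $U_\ell$ times the identity. By Lemma~\ref{lem:coding}, $U_\ell\,\pi(s)=D^{1-\ell}\pi(w)$, where $w=\sum_{i=0}^{\ell-1}\sigma^is$, that is, $w_{j+1}=c_{j+\ell}-c_j$. By Lemma~\ref{lem:marks}(i), $w$ is the constant $p$ plus $\sgn\delta$ times the indicator of $\{j+1: j\text{ is a break}\}$. Let $n$ be the break with $2n+\ell=\mu^-$. Computing $\pi(w)$ by means of $\pi_{n+1}$ gives
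\[
U_\ell\,\pi_0(s)\equiv\sgn\delta\cdot\Big(\tau^{1-\ell}\sum_{j>n}\tau^{-1-2j},\ \tau^{\ell-1}\sum_{j\le n}\tau^{2j+1}\Big)\pmod L,
\]
where $j$ runs through the breaks. The vector in parentheses is $e$.
\end{proof}

\begin{lemma}\label{lem:covector}
Let $(\mu,k)$ be a centre of non-zero class and radius $R$. Then the dual lattice $\Lambda_s^*$ contains a vector $(\tau^{\mu},-\tau^{-\mu},z)$ with $|z|\le2\tau^{-R}$.
\end{lemma}

\begin{proof}
The scalar product of $(\tau^\mu,-\tau^{-\mu})$ with $(\xi,\xi')/\sqrt5\in L$ is $(\zeta-\zeta')/\sqrt5$, where $\zeta=\tau^\mu\xi\in\OO$. This is an integer. For $m=\lfloor(\mu+1)/2\rfloor$, the scalar product with $\pi_m(s)$ is
\[
\sum_{n>m}s_n\tau^{-(2n-1-\mu)}-\sum_{n\le m}s_n\tau^{2n-1-\mu}
\equiv\sum_{n>m}(s_n-s_{\mu+1-n})\,\tau^{-(2n-1-\mu)}\pmod 1 .
\]
Here we have paired $n$ with $\mu+1-n$; the unpaired term that occurs for odd $\mu$ is an integer. By Lemma~\ref{lem:pal}, the last sum has absolute value at most $\tau^{1-R}/(1-\tau^{-2})<2\sqrt5\,\tau^{-R}$. Choose $z$ so that this sum equals $-\sqrt5\,z$.
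\end{proof}

\subsection{Recurrence and intermediate subgroups}

We treat the settings of Theorems~\ref{thm:B} and~\ref{thm:C} together. For $G=\SL_3(\R)$ and $z\in\R^2$, put
\[
u(z)=\begin{pmatrix}1&0&z_1/\sqrt5\\0&1&z_2/\sqrt5\\0&0&1\end{pmatrix},\qquad
g_0=\diag(\tau^2,\tau^{-2},1),\qquad p_0=L\times\sqrt5\,\Z .
\]
For $G=\SL_2(\R)^2$, let $p_0$ be the identity coset, and put
\[
u(z)=\left(\begin{pmatrix}1&\sqrt5z_1\\0&1\end{pmatrix},\begin{pmatrix}1&\sqrt5z_2\\0&1\end{pmatrix}\right),\qquad g_0=(D,D^{-1}).
\]
In both cases, $u(L)$ and $g_0$ fix $p_0$, and $g_0u(z)g_0^{-1}=u(D^2z)$. Hence the points $p_s=u(\pi_0(s))p_0$ depend continuously on $s$ and satisfy
\begin{equation}\label{eq:shift}
g_0p_s=p_{\sigma s}.
\end{equation}
For $G=\SL_3(\R)$ we have $p_s=\Lambda_s$. In both cases we write $\Omega=\bigcup_{s\in\Sigma}Ap_s$.

Conjugation by $A$ multiplies $z_1$ and $z_2$ by arbitrary positive numbers, independently. The group $U=u(\R^2)$ is the expanding horospherical subgroup of a one-parameter subgroup $\{a_t\}$ of $A$. By \cite[Proposition 2.2.1]{KM}, the translates by $a_t$ of a bounded open piece of any $U$-orbit equidistribute in $G/\Gamma$ as $t\to\infty$. In particular, every $AU$-orbit is dense.

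\begin{proposition}\label{prop:general}
In both settings the following hold.
\begin{enumerate}
\item[(i)] Every orbit in $\Omega$ is recurrent and is dense in $\overline\Omega$.
\item[(ii)] Each $A$-orbit contains $p_s$ for at most countably many $s\in\{0,1\}^\Z$. In particular, $\Omega$ consists of a continuum of orbits.
\item[(iii)] For $p\in\Omega$, the set $\overline\Omega\setminus Ap$ is not contained in a countable union of closed orbits of proper closed subgroups of $G$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) follows from \eqref{eq:shift} and the minimality of $\Sigma$.

For (ii), suppose that $gp_s=p_{s'}$ with $g\in A$. Then $u(-\pi_0(s'))\,g\,u(\pi_0(s))$ lies in the stabilizer of $p_0$, which is countable. For fixed $s$, this element determines $g$ and $\pi_0(s')$, and hence $s'$.

For (iii), we first claim that if a closed orbit $Y$ of a closed subgroup $H$ contains a non-empty relatively open subset of $\overline\Omega$, then $H=G$. After translating $Y$ and conjugating $H$ by an element of $A$, we may assume that this subset contains a point $p_s$ with $s\in\Sigma$. A closed orbit is embedded, and the stabilizer of $p_s$ is discrete. So every $g\in G$ that is sufficiently close to the identity and satisfies $gp_s\in\overline\Omega$ belongs to $H$. This gives $A\subseteq H$.

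By minimality, we can choose $m\ne0$ with $s'=\sigma^ms$ as close to $s$ as we please. Then $p_{s'}=u(z)p_s$, where $z=\pi_0(s')-\pi_0(s)$ is small, so $u(z)\in H$. Neither tail of $s$ is periodic, so $z_1z_2\neq0$ by Lemma~\ref{lem:coding}. Conjugating by $A$, we see that $H$ contains an open subset of $U$, and therefore all of $U$. Thus $Y$ contains the dense set $AUp_s$. It follows that $Y=G/\Gamma$, so $H$ is open and $H=G$. This proves the claim.

By the claim, a closed orbit of a proper closed subgroup meets $\overline\Omega$ in a set that is closed and nowhere dense in $\overline\Omega$. The orbit $Ap$ is a countable union of compact sets. These are also nowhere dense in $\overline\Omega$, because another orbit is dense in $\overline\Omega$. Baire's theorem now gives (iii).
\end{proof}

\section{Exceptional sets for the Gauss map and for diagonal groups}\label{sec:proofs}

It remains to show that the orbits we have built are not dense, and to find their closure in the space of lattices.

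\subsection{Continued fractions of Sturmian numbers}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The map $s\mapsto x=(b-1)\sum_{n\ge1}s_nb^{-n}$ is continuous, takes irrational values on $\Sigma$, and intertwines $\sigma$ with $T_b$. So $X$ is infinite, closed and minimal. Each partial quotient is locally constant on the irrationals. It therefore suffices to prove the limit uniformly over generic $s$.

Let $q_r$ be the denominators of the convergents of $x$. Let $r$ be large and put $m=\lfloor\log_bq_r\rfloor$. Apply Lemma~\ref{lem:cover} with $h=m$, and set
\[
m^-=\max(\ell,n+\ell)\le m,\qquad m^+=\min(n'-n,n')>m,\qquad k=\max(0,n+1).
\]
The integer $q=b^k(1+b+\dots+b^{\ell-1})$ satisfies $q<b^{k+\ell}\le b^{m^-+1}$, and
\[
qx\equiv(b-1)\sum_{j\ge k}(c_{j+\ell}-c_j)\,b^{k-j-1}\pmod1 .
\]
We insert Lemma~\ref{lem:marks}(i). The constant $p$ contributes an integer, and there is no break in $[k,n')$. Hence
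\[
\|qx\|\le b^{k-n'}\le b^{1-m^+}.
\]
If $m>m^-$, then $q<q_r$. The best approximation property of convergents then gives
\[
\frac1{2q_r}<\|q_{r-1}x\|\le\|qx\|\le b^{1-m^+},
\]
and so $m^+\le m+2$. In either case, one of $m$, $m+1$, $m+2$ equals $m^-$ or $m^+$. By the last assertion of Lemma~\ref{lem:cover},
\begin{equation}\label{eq:types}
\|(m+i)\theta+\rho'\|\le\varepsilon(m)\quad\text{for some }(i,\rho')\in\{0,1,2\}\times\{0,\rho\}.
\end{equation}

Since $q_{r+2}\ge2q_r$, the seven integers $m_j=\lfloor\log_bq_{r+2bj}\rfloor$, $0\le j\le6$, are strictly increasing. Two of them, say $m_j<m_{j'}$, satisfy \eqref{eq:types} with the same pair $(i,\rho')$. Then $\|(m_{j'}-m_j)\theta\|\le2\varepsilon(m_0)$. As $r\to\infty$, we have $m_0\to\infty$ uniformly in $x$. By \eqref{eq:null}, $m_6-m_0\to\infty$ uniformly as well. Since
\[
b^{m_6-m_0-1}\le\frac{q_{r+12b}}{q_r}\le\prod_{i=1}^{12b}\big(a_{r+i}(x)+1\big),
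\]
the limit follows.

In particular, there is an $r_0$ such that no $x\in X$ has $12b$ consecutive partial quotients equal to $1$ beyond the index $r_0$. Then no Gauss orbit starting in $X$ enters the interval of numbers whose first $r_0+12b$ partial quotients equal $1$.
\end{proof}

\subsection{The orbit closure in the space of three-dimensional lattices}

We parametrize $A$ by
\[
d(\alpha,\beta)=\diag(\tau^{\beta},\tau^{-\alpha},\tau^{-\lambda}),\qquad\text{where }\lambda=\beta-\alpha,
\]
and think of $[\alpha,\beta]$ as a window of length $\lambda$. The vector $v$ of Lemma~\ref{lem:vector} is made short by $d(\alpha,\beta)$ if the window lies well inside a gap between marks and $\lambda-\ell$ is large. If instead the window contains a mark, Lemma~\ref{lem:covector} supplies a candidate for a short dual vector. There is one such alternative for each of the three non-zero classes. For large $\lambda$, the orbit can return to a compact set only where all three are undecided. The next lemma describes the lattice at such places.

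In the rest of this subsection, all data depend on an index $i$, which we suppress, and limits are taken as $i\to\infty$.

\begin{lemma}\label{lem:three}
Let $s$ be generic and let $\alpha<\beta$ be integers. For each non-zero class $\kappa$, take a period of class $\kappa$ and length $\ell_\kappa$, with consecutive marks $\mu_\kappa^-<\mu_\kappa^+$. Let $v_\kappa\in\Lambda_s$ be the vector given by Lemma~\ref{lem:vector}. Suppose that the errors of the three periods tend to $0$, and that the integers
\begin{equation}\label{eq:exponents}
\beta-\mu_\kappa^+,\qquad\mu_\kappa^--\alpha,\qquad\ell_\kappa-\lambda
\end{equation}
are bounded above. Then, along a subsequence, each $d(\alpha,\beta)v_\kappa$ converges to a vector $w_\kappa$. The coordinates of $w_\kappa$ are, up to sign, the limits of $\tau$ raised to the exponents \eqref{eq:exponents}. If all three $w_\kappa$ are non-zero, then $d(\alpha,\beta)\Lambda_s$ converges along this subsequence to a point of $A\Z^3$.
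\end{lemma}

\begin{proof}
By Lemma~\ref{lem:marks}(ii), the marks $\mu$ of our periods satisfy $\|\mu\theta+2\rho\|\to0$ uniformly. By \eqref{eq:null}, the gaps between consecutive marks tend to infinity, and so does $\ell_\kappa$. Therefore
\[
d(\alpha,\beta)v_\kappa=\big(\tau^{\beta-\mu_\kappa^+},\ \tau^{\mu_\kappa^--\alpha},\ \pm\tau^{\ell_\kappa-\lambda}\big)+o(1).
\]
Pass to a subsequence along which the signs are constant and each of the nine integers in \eqref{eq:exponents} is constant or tends to $-\infty$. This gives the limits $w_\kappa$.

We claim that $w_\kappa$ and $w_{\kappa'}$ have disjoint supports if $\kappa\ne\kappa'$. If both first coordinates are non-zero, then $\mu_\kappa^+-\mu_{\kappa'}^+$ is constant. There are centres $(\mu_\kappa^+,k)$ and $(\mu_{\kappa'}^+,k')$, of classes $\kappa$ and $\kappa'$, whose errors tend to $0$. Hence
\[
(\mu_\kappa^+-\mu_{\kappa'}^+)\theta-(k-k')\to0 .
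\]
By \eqref{eq:null}, the two centres eventually coincide, which is impossible as their classes differ. The same argument applies to the second coordinates. For the third coordinates, it applies to the two periods in place of the two centres.

Suppose now that all $w_\kappa$ are non-zero. Then we can label the classes $\kappa_1,\kappa_2,\kappa_3$ so that $w_{\kappa_j}$ lies on the $j$-th coordinate axis. The product of the three lengths is $\tau^E$, where $E$ is the constant
\[
E=(\beta-\mu_{\kappa_1}^+)+(\mu_{\kappa_2}^--\alpha)+(\ell_{\kappa_3}-\lambda)=\mu_{\kappa_2}^--\mu_{\kappa_1}^++\ell_{\kappa_3}.
\]
The last expression shows that $\|E\theta\|\to0$, so $E=0$. Thus the $w_\kappa$ form a basis of a lattice in $A\Z^3$. The determinant of the three vectors $d(\alpha,\beta)v_\kappa$ is an integer that tends to $\pm1$. So these vectors eventually form a basis of $d(\alpha,\beta)\Lambda_s$, and the lemma follows.
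\end{proof}

\begin{proposition}\label{prop:upper}
We have $\overline\Omega\subseteq\Omega\cup A\Z^3$.
\end{proposition}

\begin{proof}
Let $\Lambda\in\overline\Omega$. Generic sequences are dense in $\Sigma$, so $\Lambda$ is a limit of lattices $d(\alpha,\beta)\Lambda_s$ with $s$ generic. We may pass to subsequences freely. Since $\Omega\cup A\Z^3$ is $A$-invariant, we may also change $\alpha$ and $\beta$ by bounded amounts. In particular, we take them to be integers. The lattices and their duals converge, so neither can contain non-zero vectors that tend to $0$.

The dual of $d(\alpha,\beta)\Lambda_s$ contains $(0,0,\tau^\lambda/\sqrt5)$, so $\lambda$ is bounded below. Suppose that $\lambda$ is bounded. Since $d(2,2)=g_0$, we can use \eqref{eq:shift} to replace $s$ by a shift of itself and make $\alpha$ and $\beta$ bounded. Then $\Lambda\in\Omega$, by the compactness of $\Sigma$.

We may therefore assume that $\lambda\to\infty$, and that $\lambda\theta$ converges in $\R/\Z$. If the limit is $k\theta$ for an integer $k$, we replace $\beta$ by $\beta-k$. After this normalization,
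\begin{equation}\label{eq:normal}
\text{if $R>\lambda$ are integers with $\|R\theta\|\to0$, then $R-\lambda\to\infty$.}
\end{equation}
Indeed, if $R-\lambda$ were a constant $k>0$ along a subsequence, the limit would be $-k\theta$.

Fix a non-zero class $\kappa$. Among the periods of class $\kappa$ and length at most $\lambda$, choose the one whose error $\delta$ is least in absolute value. Then $\delta\to0$. Let $\ell_\kappa\le\lambda$ be its length, and let
\[
\mu_\kappa^-\le(\alpha+\beta)/2<\mu_\kappa^+
\]
be consecutive marks. Let $\mu$ be either of them. By Lemma~\ref{lem:marks}(ii), there is a centre $(\mu,k)$ of class $\kappa$ whose error is less than $|\delta|$ in absolute value. Its radius $R$ satisfies $\|R\theta\|<|\delta|$, and $R>\lambda$ by the minimality of $|\delta|$. So $R-\lambda\to\infty$ by \eqref{eq:normal}. By Lemma~\ref{lem:covector}, the dual of $d(\alpha,\beta)\Lambda_s$ contains a non-zero vector
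\[
\big(\tau^{\mu-\beta},\ -\tau^{\alpha-\mu},\ O(\tau^{\lambda-R})\big).
\]
Hence $\beta-\mu$ and $\mu-\alpha$ cannot both tend to $+\infty$ along any subsequence. Since $\beta-\mu_\kappa^-$ and $\mu_\kappa^+-\alpha$ are at least $\lambda/2$, both $\mu_\kappa^--\alpha$ and $\beta-\mu_\kappa^+$ are bounded above.

Thus Lemma~\ref{lem:three} applies. The limits $w_\kappa$ are non-zero, because the $v_\kappa$ are non-zero and the lattices converge. We conclude that $\Lambda\in A\Z^3$.
\end{proof}

\begin{proposition}\label{prop:lower}
We have $A\Z^3\subseteq\overline\Omega$.
\end{proposition}

\begin{proof}
Fix a generic $s$. Let $P_i/Q_i$ be the convergents of $\theta$. For large $i$, consider the periods
\[
Y_1=(Q_i,P_i),\qquad Y_2=(Q_{i-1},P_{i-1}),\qquad Y_3=Y_1-Y_2 .
\]
They represent the three non-zero classes. Their errors $\delta_1,\delta_2,\delta_3$ tend to $0$, and satisfy $|\delta_1|<|\delta_2|$ and $|\delta_3|=|\delta_1|+|\delta_2|$. By the best approximation property,
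\begin{equation}\label{eq:best}
|j\theta-r|\ge|\delta_2|\qquad\text{for all integers $r$ and $0<j<Q_i$.}
\end{equation}
Choose a centre $(\beta,k)$ in the class of $Y_3$ with error $|y|<|\delta_2|-|\delta_1|$, and put $\alpha=\beta-Q_i$. By Lemma~\ref{lem:marks}(ii), $\beta$ is a mark of $Y_3$. The centre $(\beta,k)-Y_1$ shows in the same way that $\alpha$ is a mark of $Y_2$.

We claim that no $Y_t$ has a mark strictly between $\alpha$ and $\beta$. Such a mark would come from a centre $(\beta,k)-(j,r)$ with $0<j<Q_i$ and $(j,r)\equiv Y_3-Y_t \pmod 2$, and we would have
\[
|j\theta-r|<|\delta_t|+|y|<|\delta_t|+|\delta_2|-|\delta_1| .
\]
For $t=1$, the pair $(j,r)$ violates \eqref{eq:best}. For $t=2$, the integer pair $(Y_1-(j,r))/2$ violates it. For $t=3$, the integer pair $(j,r)/2$ does. This proves the claim.

Each $Y_t$ therefore has consecutive marks $\mu^-\le\alpha$ and $\mu^+\ge\beta$, and its length is at most $Q_i=\lambda$. So Lemma~\ref{lem:three} applies. One of the exponents \eqref{eq:exponents} vanishes for each period: the third for $Y_1$, the second for $Y_2$, and the first for $Y_3$. Hence the three limit vectors are non-zero, and $\overline\Omega$ contains a point of $A\Z^3$.
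\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Propositions~\ref{prop:upper} and~\ref{prop:lower} give $\overline\Omega=F$. In view of Proposition~\ref{prop:general}, only the dimension and the dependence on $\theta$ remain.

The shift $\Sigma$ has $2N+1$ words of length $2N$. So $\pi_0(\Sigma)$ is covered by $2N+1$ sets of diameter $O(\tau^{-2N})$, and it has box dimension $0$. The set $\Omega$ is a smooth image of $A\times\pi_0(\Sigma)$, so its Hausdorff dimension is at most $2$. The orbit $A\Z^3$ has dimension $2$.

Finally, fix $\theta$ and $s\in\Sigma_\theta$. The lattice $\Lambda_s$ has no non-zero vector on the first axis, so it does not lie in $A\Z^3$. If $\theta'$ gives the same set $F$ as $\theta$, then $A\Lambda_s$ must therefore contain $\Lambda_{s'}$ for some $s'\in\Sigma_{\theta'}$. By Proposition~\ref{prop:general}(ii), there are only countably many such $s'$, and each determines $\theta'$. So the map $\theta\mapsto F$ is countable-to-one.
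\end{proof}

\subsection{The Hilbert modular space}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By Proposition~\ref{prop:general}, it suffices to show that $\overline\Omega\ne G/\Gamma$. Compact $A$-orbits exist, by the theorem of Prasad and Raghunathan \cite{PR} that every Cartan subgroup has a compact orbit on $G/\Gamma$. We show that $\overline\Omega$ contains none.

For $p=(g_1,g_2)\Gamma$, let $\sys(p)$ be the infimum of $|g_1v|\,|g_2v'|$ over the non-zero $v\in\OO^2$. We have $\sys(p_0)\ge1$, and $\sys(gp)\le\|g_1\|_{\mathrm{op}}\|g_2\|_{\mathrm{op}}\sys(p)$ for all $g=(g_1,g_2)\in G$ and all $p$. So $\sys$ is positive and continuous. It is therefore enough to prove that its infimum on every orbit in $\overline\Omega$ is $0$.

Parametrize $A$ by $d(h,m)=(D^{h+m},D^{h-m})$, so that $d(0,1)=g_0$. The vector $v=(1,0)$ gives
\begin{equation}\label{eq:down}
\sys(d(h,m)p_s)\le\tau^{2h}.
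\end{equation}
Now let $s$ be generic, and let $n<n'$ be consecutive breaks of a period of length $\ell$. By Lemma~\ref{lem:vector}, there is a vector $v=(\xi,U_\ell)\in\OO^2$ such that $u(\pi_0(s))$ maps $(v,v')$ to
\[
\Big(\big(O(\tau^{-2n'-\ell}),U_\ell\big),\ \big(O(\tau^{2n+\ell}),U_\ell\big)\Big).
\]
Applying $d(h,m)$ and multiplying the two lengths, we obtain
\begin{equation}\label{eq:square}
\sys(d(h,m)p_s)\le C\,\tau^{-2\min(h-\ell,\ n'-n-h,\ m-n-\ell,\ n'-m)}
\end{equation}
with an absolute constant $C$.

By \eqref{eq:down}, the infimum of $\sys$ is $0$ on every orbit in $\Omega$. Let $p\in\overline\Omega\setminus\Omega$. After moving $p$ within its orbit, we may write $p=\lim_i d(h_i,m_i)p_{s^{(i)}}$, where $h_i$ and $m_i$ are integers and $s^{(i)}$ is generic with parameter $\rho_i$. By \eqref{eq:down}, $h_i$ is bounded below. If it were bounded along a subsequence, then \eqref{eq:shift} and compactness would give $p\in\Omega$. So $h_i\to\infty$.

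Fix an integer $R\ge1$. By \eqref{eq:null}, for large $i$ each of the sets
\[
B_i=\{k\in\Z:\|k\theta\|\le\varepsilon(h_i)\},\qquad B_i'=\{k\in\Z:\|k\theta+\rho_i\|\le\varepsilon(h_i)\}
\]
is $4R$-separated. Hence we can choose $h\in\{h_i,h_i+2R\}$ at distance at least $R$ from $B_i$, and $m\in\{m_i,m_i+2R\}$ at distance at least $R$ from $B_i'$. Apply Lemma~\ref{lem:cover} to $(h,m)$. Then $\ell$ and $n'-n$ lie in $B_i$, while $n+\ell$ and $n'$ lie in $B_i'$. So the minimum in \eqref{eq:square} is at least $R$.

The difference $(h-h_i,m-m_i)$ is constant along a subsequence. Passing to the limit, we find $g\in A$ with $\sys(gp)\le C\tau^{-2R}$. Since $R$ is arbitrary, the infimum of $\sys$ on $Ap$ is $0$.
\end{proof}

\section{Open directions}\label{sec:open}

\subsection{Other subshifts}

Our proofs use the exact balance of Sturmian sequences, expressed in Lemma~\ref{lem:marks}(i), and not merely their low complexity.

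\begin{question}
For which infinite minimal subshifts $\Sigma\subseteq\{0,1\}^\Z$ does the set $\bigcup_{s\in\Sigma}A\Lambda_s$ fail to be dense? Can such a subshift be weakly mixing? Does Problem~\ref{prob} have a positive answer for sets that carry a non-atomic weakly mixing measure?
\end{question}

\subsection{What remains of the orbit closure conjecture}

The set $F$ in Theorem~\ref{thm:B} contains the closed orbit $A\Z^3$, so it is consistent with the following weaker statement.

\begin{question}
Does every non-empty closed $A$-invariant subset of $\SL_3(\R)/\SL_3(\Z)$ meet a closed orbit of a proper reductive subgroup containing $A$?
\end{question}

Our construction also depends on the presence of a cusp.

\begin{question}
Let $\Gamma$ be a cocompact lattice in $\SL_3(\R)$. Can an $A$-orbit in $\SL_3(\R)/\Gamma$ be recurrent and non-dense without lying in a closed orbit of a proper closed subgroup?
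\end{question}

\end{document}
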